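\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Def}[Th]{Definition}
\numberwithin{equation}{section}
\newcommand{\Pf}{\noindent{\bf Proof}:\quad}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
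\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Brill--Noether Theory of Random Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

How small can the degree of a meromorphic function on a random Riemann
surface be? More generally, does a surface glued at random from
triangles behave, as an algebraic curve, like a general point of moduli
space?

For a compact Riemann surface $S$ of genus $g$, let $d_r(S)$ be the
least degree of a line bundle on $S$ with $r+1$ independent holomorphic
sections. Thus $d_1(S)$ is the gonality, the least degree of a
non-constant meromorphic function. Every surface satisfies
\begin{equation}\label{BN}
d_r(S)\le \Big\lceil r+\frac{r}{r+1}\,g\Big\rceil
\end{equation}
(\cite{KL}), and the Brill--Noether theorem of Griffiths and Harris
\cite{GH} says that equality holds outside a proper subvariety of
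moduli space.

Brooks and Makover \cite{BM} associate to an oriented $3$-regular graph
$(\Gamma,\calO)$ on $2n$ vertices a cusped hyperbolic surface
$S^O(\Gamma,\calO)$, made of $2n$ ideal triangles, and its conformal
compactification $S^C(\Gamma,\calO)$. They propose a random choice of
$(\Gamma,\calO)$, with law $\Prob_n$, as a model of the typical Riemann
surface. The Brill--Noether theorem says nothing about this model. For
each $n$ it produces finitely many surfaces, all defined over number
fields, and there is no continuous parameter to put in general
position. We show that the conclusion of the theorem holds nevertheless,
to leading order in the genus.

A sequence of holomorphic maps $S^C\to\PP^r$ of degree $d=O(n)$, viewed
from a random triangle, gives in the limit a random holomorphic map
$\HH^2\to\PP^r$ whose law is invariant under $PSL(2,\mathbb Z)$. The
limits which can occur on random graphs are the {\em typical curves} of
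\S1 and \S2. They have a degree, normalized to correspond to $d/n$. Our
main technical result, proved in \S5, is:

\begin{Th}\label{curves}
A typical curve in $\PP^r$ which is not contained in a hyperplane has
degree at least $\dfrac{r}{2(r+1)}$.
\end{Th}

Since the genus $g$ of $S^C=S^C(\Gamma,\calO)$ is asymptotic to $n/2$,
this leads to:

\begin{Th}\label{main}
For every $\eps>0$, each of the following holds with probability
tending to $1$ as $n\to\infty$.
\begin{description}
\item{(a)} For all $r\ge1$,
$$\Big|\,d_r(S^C)-r-\frac{r}{r+1}\,g\,\Big|\le\eps g.$$
\item{(b)} The gonality of $S^C$ is at least $(\frac12-\eps)g$.
\item{(c)} The Clifford index of $S^C$ is at least $(\frac12-\eps)g$.
\item{(d)} Over any number field of definition, $S^C$ has only finitely
many points of degree at most $(\frac14-\eps)g$.
\end{description}
\end{Th}

Part (b) is the case $r=1$ of (a). Part (c) follows because the Clifford
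index is at least $d_1-3$ \cite{CM}. Part (d) follows from the theorem
of Faltings and Frey \cite{Fr}, by which a curve with infinitely many
points of degree at most $d$ has $d_1\le2d$. By (\ref{BN}), the
constants in (a), (b) and (c) are optimal. We do not obtain a rate for
the error term, and we do not prove that equality holds exactly in
(\ref{BN}).

The lower bounds previously available come from the first eigenvalue.
The inequality of Li and Yau \cite{LY} was applied to covers of a fixed
curve by Zograf, Abramovich \cite{Ab}, and Ellenberg, Hall and Kowalski
\cite{EHK}, and it was extended to $\PP^r$ by Bourguignon, Li and Yau
\cite{BLY}. With the spectral gap of \cite{BM} it gives $d_1\ge cg$. With
the asymptotically optimal gap $\frac14-o(1)$ of Shen and Wu \cite{SW} it
gives
$$d_r\ge\Big(\frac14-o(1)\Big)\frac{r}{r+1}\,g .$$
Theorem \ref{main} supplies the missing factor $4$. One should not expect
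to get this factor from the spectral gap and the local geometry alone.
For $N$ prime, the modular curves $X_1(N)$ come from $3$-regular graphs
with few short cycles, and Selberg's conjecture gives them the gap
$\frac14$, yet their gonality is at most $(\frac{11}{35}+o(1))g$
\cite{vHS}. Related questions have been studied for cyclic covers of
a general curve \cite{Sch} and for random graphs \cite{DJKM}.

The proof of Theorem \ref{curves} is by induction on $r$. For a typical
curve of too small a degree, the inductive hypothesis makes the pullback
of the tangent bundle of $\PP^r$ semistable, so that it carries an almost
Hermitian--Einstein metric (\S2). In this metric, the gap $\frac14$ is
exactly what is needed to make the curve rigid. Two nearby copies of it,
on graphs which differ in a proportion $\delta$ of their edges, agree to
a precision which is almost exponential in $1/\delta$, up to $e^{o(n)}$
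choices (\S3). So if we cut a proportion $\delta$ of the edges and reglue
them at random, the curve survives with probability at most $e^{-cn}$,
where $c$ {\em does not depend on $\delta$}. Using many values of $\delta$
in turn, we find that the curve is superexponentially rare (\S4).

The notion of a typical process is adapted from Backhausz and Szegedy
\cite{BS}, and the counting in Lemma \ref{entropy} is of the kind used
there and by Bowen \cite{Bow}. Section 2 adapts the method of Uhlenbeck
and Yau \cite{UY} and Simpson \cite{Si} to random bundles.

\section{Local Limits of Surfaces and $3$-Regular Graphs}

In this section we describe the model and its local limits.

Let $\Omega=\{1,\dots,6n\}$ be a set of half-edges, divided into $2n$
cyclically ordered triples. A perfect matching $\sigma$ of $\Omega$
determines an oriented graph, and $\Prob_n$ is the uniform measure on
matchings. The {\em distance} between two matchings is the proportion of
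$\Omega$ on which they differ.

The group $G=PSL(2,\mathbb Z)$ is generated by $a:z\mapsto-1/z$ and by
the rotation $b$ of the ideal triangle $(0,1,\infty)$. It acts on the
right on $\Omega$, with $a$ acting by $\sigma$ and $b$ rotating the
triples, and
$$S^O(\sigma)=(\Omega\times\HH^2)\big/\big((x\gamma,z)\sim(x,\gamma z)\big).$$
Let $D$ be the third of the triangle $(0,1,\infty)$ adjacent to the
imaginary axis. Up to a null set, every $S^O(\sigma)$ is the same space
$Z=\Omega\times D$, which we give its normalized area measure. The
elements of $G$ correspond to the half-edges of the tree dual to the
Farey tessellation.

There are sets $\calG_n$ of matchings, with $\Prob_n[\calG_n]\to1$, such
that uniformly for $\sigma\in\calG_n$:
\begin{description}
\item{(i)} $S^O(\sigma)$ is connected, and its spectrum on functions of
mean zero lies in $[\frac14-o(1),\infty)$;
\item{(ii)} each $\gamma\ne1$ in $G$ fixes $o(n)$ points of $\Omega$.
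\end{description}
The spectral statement is the cusped form of the main theorem of
\cite{SW}, from which the compact form is deduced there. Property (ii)
is the scarcity of short cycles \cite{Bol}. It implies that there are
$o(n)$ cusps, so that $g=(\frac12+o(1))n$. It also implies that the points
of injectivity radius below any given bound have measure $o(1)$.

A {\em labelling} is a map $y$ from $\Omega$ to a Polish space. Its
{\em empirical law} is the law of $(y(x\gamma))_{\gamma\in G}$ for $x$
uniform in $\Omega$. Consider a sequence $\sigma_n\in\calG_n$ with tight
labellings, and possibly with some further matchings of $\Omega$. Along a
subsequence, this structure, seen from a uniform root $x$, converges in
law in the sense of Benjamini and Schramm. We call the result a {\em
limit}, and still write $x$ for its root. The moves $x\mapsto x\gamma$
preserve its law, and by (ii) the points $x\gamma$ are distinct.

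A {\em field} on a limit is a measurable family of functions $f_x$ on
$\HH^2$ with $f_{x\gamma}=f_x\circ\gamma$. Its mean $\E f$, and
probabilities $\Pr$, are taken over the root $x$ and a uniform point
$z\in D$. As on a surface of finite area, the geodesic flow preserves
this measure. In particular, convolution with a radial kernel $k$
multiplies the mean by $\int k$. We write $\Delta=\operatorname{div}\nabla$.

\begin{Lm}\label{basic}
\begin{description}
\item{(a)} If $f$ is an integrable field and $\Delta f\ge f_1$ as
distributions, where the field $f_1$ has integrable negative part, then
$\E f_1\le0$.
\item{(b)} If $f$ is a bounded field, locally in $H^1$, then
$\E|\nabla f|^2\ge\frac14\Var f$. In particular, $G$-invariant functions
of $x$ are constant.
\end{description}
\end{Lm}

\Pf For (a), take a smooth, compactly supported radial probability kernel
$k$. Then $\E f_1=\E(k*f_1)\le\E((\Delta k)*f)=0$.

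For (b), let $\E f=0$. We have $\E(f\,e^{\tau\Delta}f)\le e^{-\tau/4}\E
f^2$. Indeed, this follows from (i) when $f$ depends continuously on a
bounded neighborhood of the root, and such fields are dense in $L^2$. On
the other hand, $\E f^2-\E(f\,e^{\tau\Delta}f)$ is half the mean of
$|f(z)-f(z')|^2$, where $z'$ is distributed by the heat kernel at $z$.
Integrating along geodesics bounds it by $(\tau+o(\tau))\E|\nabla f|^2$.
Let $\tau\to0$. \qed

\begin{Def}
A $G$-invariant law is {\em typical} if, for each of its weak
neighborhoods $O$,
$$\limsup_{n\to\infty}\ \Prob_n[\sigma\text{ has a labelling with
empirical law in }O]>0.$$
A random function $F$ on $\HH^2$ is typical if the law of
$(F\circ\gamma)_{\gamma\in G}$ is typical.
\end{Def}

Typical laws occur on limits, so Lemma \ref{basic} applies to them. They
form a closed set. The image of a typical law under a measurable
equivariant map is typical, as one sees by approximating the map in
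probability by finite-valued local rules which are continuous almost
everywhere.

The next lemma is the point at which random graphs differ from the
graphs of $X_1(N)$. For a finite subtree $\calT$ of the Farey tree
containing the triangle $(0,1,\infty)$, let $|\calT|$ be its number of
vertices. Let $W(\calT)\subset G$ consist of both halves of all edges
which meet $\calT$, so that $|\calT|\le|W(\calT)|\le6|\calT|$.

\begin{Lm}\label{entropy}
Let $(y_\gamma)$ be typical, with values in $\{0,1\}$ and $0<\E y_1<1$.
There is $c_0>0$ such that, for every $\calT$, the Shannon entropy
satisfies
$$\Ent\big((y_\gamma)_{\gamma\in W(\calT)}\big)\ge c_0|\calT|-1.$$
\end{Lm}

\Pf Write $\Ent$ for this entropy, and put $N=|\calT|$. The tree has $N-1$
internal edges, and $N+2$ further half-edges at its vertices, which we
call outgoing. Choose $k=\lfloor n/(100N)\rfloor$ independent uniform
roots $x_i\in\Omega$. Call $x_i\gamma$ {\em covered} if $\gamma$ lies on an
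internal edge. Call it {\em free} if $\gamma$ is outgoing and $x_i\gamma$ is
not covered.

Let $\sigma\in\calG_n$ carry a labelling $y$ whose empirical law is close
to the given one. A half-edge with a large tree-like neighborhood is free
with probability at least an absolute positive constant. Changing one
root affects $O(N)$ half-edges. Hence, for all but a vanishing proportion
of the choices of roots, the sets
$$\Omega_0=\{x\text{ free}:y(\sigma x)=0\},\qquad
\Omega_1=\{x\text{ free}:y(x)=1\}$$
have at least $cn$ elements each, where $c$ depends only on $\E y_1$.
Clearly $\sigma(\Omega_0)\cap\Omega_1=\emptyset$. For most choices, too,
the sequence of the $k$ patterns $(y(x_i\gamma))_{\gamma\in W(\calT)}$ has
empirical entropy at most $\Ent+\frac12$. For large $n$, there are at most
$e^{k(\Ent+1)}$ such sequences.

Now fix the roots and one such sequence, and let $\sigma$ be random.
Reveal $\sigma$ on the covered half-edges. This determines the free
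half-edges. Reading the labels at each of them from the first pattern in
which it is outgoing determines $\Omega_0$ and $\Omega_1$. The rest of
$\sigma$ is uniform. If both sets have at least $cn$ elements, then
matching the elements of $\Omega_0$ one at a time shows that
$\sigma(\Omega_0)\cap\Omega_1=\emptyset$ has probability at most $e^{-c'n}$,
with $c'=c'(c)>0$. Since the law is typical, $e^{k(\Ent+1)-c'n}$ cannot
tend to $0$. \qed

\section{Hermitian--Einstein Metrics}

For a holomorphic bundle on $\HH^2$ with Hermitian metric $H$, written in
a holomorphic frame, we normalize the curvature as
$$K_H=-2(\Im z)^2\,\partial_{\bar z}(H^{-1}\partial_zH),$$
and we put $|\db f|^2=2(\Im z)^2|\partial_{\bar z}f|^2$. A holomorphic
section $v$ then satisfies
\begin{equation}\label{subh}
\Delta\log|v|\ge-\langle K_Hv,v\rangle/|v|^2 .
\end{equation}

A holomorphic map $F:\HH^2\to\PP^r$ is a line subbundle $L$ of the trivial
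bundle $\C^{r+1}$. Let $Q=\C^{r+1}/L$. With the metrics induced from
$\C^{r+1}$, the curvature of $L^*$ is the energy density $e$ of $F$, a
constant multiple of $|dF|^2$. The curvature of $Q$ is non-negative and
has trace $e$. A {\em typical curve} is a typical random holomorphic map
$F$ whose degree
$$\deg F=\E e$$
is finite. For a map $S^C\to\PP^r$ of degree $d$, the mean of $e$ over
$S^O$ is $2\pi d/2\pi n=d/n$.

The degree of an invariant random subbundle of $Q$ is the mean trace of its
curvature. We call $Q$ {\em semistable} if every holomorphic subbundle $Q'$
of rank $k$, for which the pair $(F,Q')$ is typical, has degree at most
$\frac kr\deg F$.

We will use the following case of the regularity theorem of \cite{UY}.

\begin{Lm}\label{reg}
Let $\pi$ be a map of class $H^1_{loc}$ from $\HH^2$ to the orthogonal
projections of $\C^{r+1}$, with $(1-\pi)\db\pi=0$. Then $\pi$ is the
projection onto a holomorphic subbundle.
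\end{Lm}

\Pf The hypothesis gives $[\pi,\partial_{\bar z}\pi]=\partial_{\bar z}\pi$
and $[\pi,\partial_z\pi]=-\partial_z\pi$. Hence
$\operatorname{div}[\pi,\nabla\pi]=0$, which says that $\pi$ is a weakly
harmonic map to a Grassmannian. Such maps from a surface are smooth
\cite{He}. \qed

\begin{Prop}\label{HE}
Let $F$ be a typical curve of degree $s$ with $Q$ semistable, and let
$\beta>0$. Let $E$ be $Q$ or $L^*$, let $H_0$ be its induced metric, and let
$\mu$ be $s/r$ or $s$ respectively. There is a smooth metric
$H=H_0e^\Theta$ on $E$, depending measurably and equivariantly on $F$, with
$$\E|\Theta|<\infty\qquad\text{and}\qquad\E|K_H-\mu|\le\beta.$$
\end{Prop}

\Pf Write $K_0=K_{H_0}$, which is integrable. Let $\phi$ be a smooth
function with primitive $\Phi$. Since $K_H-K_0$ is the $\bar
z$-derivative of $e^{-\Theta}\partial e^\Theta$ times $-2(\Im z)^2$, and
$\tr(\phi(\Theta)e^{-\Theta}\partial e^\Theta)=\partial\tr\Phi(\Theta)$, we
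have
\begin{equation}\label{ident}
\tfrac12\Delta\tr\Phi(\Theta)+\tr\big(\phi(\Theta)(K_H-K_0)\big)
=\sum_{i,j}\frac{(\phi(\lambda_i)-\phi(\lambda_j))
(e^{\lambda_i-\lambda_j}-1)}{(\lambda_i-\lambda_j)^2}\,|(\db\Theta)_{ij}|^2 .
\end{equation}
Here the entries are taken in an orthonormal eigenbasis of $\Theta$, with
eigenvalues $\lambda_i$, and the quotient is extended by continuity.

We first solve, for $0<\eps<1$, the equation
\begin{equation}\label{pert}
K_H-\mu+\eps\Theta=0 .
\end{equation}
On any closed disk it has a smooth solution equal to $H_0$ on the boundary
\cite[Theorem 5.1]{ZZZ}. Taking $\phi(\lambda)=\lambda$ in (\ref{ident}), and
keeping only the diagonal terms, gives
$\frac12\Delta|\Theta|\ge\eps|\Theta|-|K_0-\mu|$. By the maximum principle,
$$|\Theta|\le b_\eps:=(\eps-\tfrac12\Delta)^{-1}|K_0-\mu| .$$
The field $\eps b_\eps$ is the convolution of $|K_0-\mu|$ with a probability
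kernel. So it is finite, and it is uniformly integrable as $\eps$ varies.

For two solutions $H_1$ and $H_2=H_1e^{X}$, the same computation based at
$H_1$ gives
$$\tfrac12\Delta|X|\ge\eps\tr\big(X(\Theta_2-\Theta_1)\big)/|X|\ge\eps|X| .$$
The last inequality holds because $\tr(X\Theta)$ is the derivative of
$\frac12\dist(H_0,\cdot)^2$ along the geodesic $H_1e^{tX}$ in the space of
Hermitian metrics, which is non-positively curved. Hence the distance
between the solutions on two large disks is at most twice the
$(\eps-\frac12\Delta)$-harmonic extension of $b_\eps$ from any circle inside
both. As $b_\eps$ is a potential, this extension tends to $0$ when the circle
goes to infinity. So the solutions converge locally uniformly, to a limit
which does not depend on the exhaustion and is therefore equivariant. By
the interior estimates for (\ref{pert}) (see \cite{ZZZ}), the limit is a
smooth solution.

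Put $Y=K_H-\mu=-\eps\Theta$, with eigenvalues $a_i$. These fields are
uniformly integrable, and $\E\tr Y=0$ by Lemma \ref{basic}(a) applied to
$\pm\tr\Theta$. Let $\psi$ be smooth, bounded and non-decreasing, with
$\psi(0)=0$. Take $\phi(\lambda)=-\psi(-\eps\lambda)$ in (\ref{ident}) and
apply Lemma \ref{basic}(a). We get
\begin{equation}\label{simp}
\E\sum_{i,j}c_\eps(a_i,a_j)|(\db Y)_{ij}|^2+\E\tr(\psi(Y)Y)
\le\E\tr\big(\psi(Y)(K_0-\mu)\big),
\end{equation}
where
$$c_\eps(a,a')=\frac{(\psi(a')-\psi(a))(e^{(a'-a)/\eps}-1)}{(a'-a)^2}\ge0,
\qquad c_\eps(a,a)=\frac{\psi'(a)}{\eps}.$$
With $\psi=\arctan$, the diagonal terms show that $\E|\nabla\tr
f(Y)|^2=O(\eps)$ for every smooth $f$ of compact support. By Lemma
\ref{basic}(b), the eigenvalues of $Y$ converge in probability to constants,
along some sequence $\eps\to0$. These constants have sum zero. If they all
vanish, then $\E|Y|\to0$ and we are done. This is always the case for $E=L^*$.

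Suppose then that $E=Q$ and that exactly $k\ge1$ of the constants are
positive, with sum $c>0$. Choose $\psi$ equal to $1$ near these and equal to
$0$ near $(-\infty,0]$, and put $\pi_\eps=\psi(Y)$. Uniformly in $a$ and $a'$,
$$c_\eps(a,a')\ge(1-o(1))\Big(\frac{\psi(a')-\psi(a)}{a'-a}\Big)^2 .$$
So (\ref{simp}) gives
$$\E\tr(\pi_\eps K_0)-\E|\db\pi_\eps|^2\ge k\mu+c-o(1).$$
In particular the $\pi_\eps$, regarded as matrices acting on $\C^{r+1}$, are
bounded in mean in $H^1_{loc}$, and hence tight in $L^2_{loc}$. Moreover
$c_\eps(a,a')\to\infty$ when $a'$ is near a positive constant and $a$ is near
a non-positive one. Therefore $\E|(1-\pi_\eps)(\db\pi_\eps)\pi_\eps|\to0$.

A weak limit $(F,\pi)$ of the pairs $(F,\pi_\eps)$ is typical, and $\pi$ is a
projection of rank $k$ with $(1-\pi)\db\pi=0$. By Lemma \ref{reg}, applied to
the preimage of its image in $\C^{r+1}$, it defines a holomorphic subbundle
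$Q'$. By the Gauss equation and lower semicontinuity,
$$\deg Q'=\E\tr(\pi K_0)-\E|\db\pi|^2\ge k\mu+c .$$
This contradicts semistability. \qed

\section{Rigidity of Curves of Small Degree}

Fix $r$ and $s$ such that
$$\kappa:=s+\frac sr<\frac12 .$$
Consider a typical curve of degree $s$, together with metrics on $L^*$ and
$Q$ satisfying the conclusion of Proposition \ref{HE} for some $\beta$. Write
the norm on $L^*$ as $e^u$ times the induced norm, and the metric on $Q$ as
$H_0e^\Theta$. We call the random smooth function $y=(L,u,\Theta)$ on $\HH^2$
a {\em $\beta$-curve}. It is typical.

In this section, labels are smooth functions of this form. A labelling
gives a function $(x,z)\mapsto y(x)(z)$ on $Z$, with values in a fixed
manifold. We call two labellings {\em $\eta$-close} if these functions are
within $\eta$ of each other outside a set of measure $\eta$. For two values
$y$ and $y'$, let $d=d(L,L')$ be the sine of the angle between the lines.
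Let $w=w(y,y')$ be the norm of the natural map $L'\to Q$, in the metrics
given by $u'$ and $\Theta$. Then
\begin{equation}\label{wd}
e^{-|u'|-|\Theta|}\,d\le w\le e^{|u'|+|\Theta|}\,d .
\end{equation}

\begin{Prop}\label{rigid}
For every small $p>0$ there is $\beta>0$ such that, for every $\beta$-curve,
there are $\eta,\delta_0>0$ with the following property. Fix
$\delta<\delta_0$, and put
$$t=\frac{\beta}{\delta\log(1/\delta)} .$$
Let $\calH_n$ be families of labelled matchings in $\calG_n$ whose empirical
laws tend uniformly to that of the $\beta$-curve. Suppose that any two
members of $\calH_n$ are at distance at most $3\delta$ and have $\eta$-close
labellings. Then $\calH_n$ is a union of $e^{o(n)}$ classes, such that any
two members of a class satisfy
$$\Pr[\,d>e^{-t}\,]\le2p .$$
\end{Prop}

\Pf Say that a subfamily has {\em width $\rho$} if $\Pr[w>\rho]\le p$ for
each ordered pair of its members. If $\eta$ is small, $\calH_n$ has width $1$.
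We will show that, for fixed $\rho\in[e^{-2t},1]$, a subfamily of width
$\rho$ is a union of $e^{o(n)}$ subfamilies of width $\rho/2$. The number of
steps needed to reach width $e^{-2t}$ does not depend on $n$. The
proposition then follows from (\ref{wd}), as $t$ is large when $\delta$ is
small.

Take two members $(\sigma,y)$ and $(\sigma',y')$ of a subfamily of width
$\rho$, and pass to a limit. We use $\sigma$ to define fields, and regard
$y'$, a function on $Z$, as a field. It is smooth away from the union
$\Sigma$ of the ideal edges along which $\sigma\ne\sigma'$.

Below, $C$ depends only on $\kappa$ and $r$. In Steps 1 and 2, $o(1)$ denotes
a quantity which, for a given $\beta$-curve, tends to $0$ with $\eta$ and
$\delta$, uniformly in $\rho$ and in the pair. We choose a large number $T$
first, then $\beta$, and then $\eta$ and $\delta_0$.

\medskip\noindent{\bf Step 1: $w/\rho$ is rarely large.}
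Put $U=\log(w/\rho)$. The map $L'\to Q$ is holomorphic away from $\Sigma$. So
by (\ref{subh}) we have there
$$\Delta U^+\ge-\kappa-\nu,\qquad\text{where }\nu\ge0,\quad\E\nu\le2\beta .$$

A point at height $h$ in the cusp of the modular surface is within distance
$10$ of at most $Ch$ Farey edges. Hence
$$\Pr[\dist(z,\Sigma)\le10]\le C\int_{1/2}^\infty\min(1,\delta h)\frac{dh}{h^2}
\le C\delta\log(1/\delta).$$
By (\ref{wd}), $U^+\le2t+|u'|+|\Theta|$. So the contribution of this
neighborhood of $\Sigma$ to $\E U^+$ is at most $C\beta+o(1)$. On a ball of
radius $2$ which misses $\Sigma$, the Riesz representation gives the standard
estimate
$$\int_{B(z,1)}|\nabla U^+|\le C\int_{B(z,2)}(U^++\kappa+\nu).$$
Let $\chi$ be a field with values in $[0,1]$ and bounded derivatives, equal
to $0$ within distance $4$ of $\Sigma$ and to $1$ beyond distance $6$. It
follows that $V=\chi U^+$ satisfies, everywhere,
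$$\Delta V\ge-\kappa-\tilde\nu,\qquad\tilde\nu\ge0,\quad\E\tilde\nu\le C\beta,$$
once $\delta$ is small. Also $\Pr[V>0]\le p$.

Since $\kappa<\frac12$, we may fix $q>1$ and $p_0>0$ with
$q\kappa<\frac12(1-p_0)$. Assume $p\le p_0$, and put
$f=e^{q\min(V,T+1)}-1$. Apply Lemma \ref{basic}(a) to the function of $V$ whose
derivative is $f^2+2f$. This gives
$$\frac2q\,\E|\nabla f|^2\le\kappa\,\E(f^2+2f)+C\beta e^{2qT}.$$
As $f$ vanishes with probability at least $1-p_0$, Lemma \ref{basic}(b) gives
$\E|\nabla f|^2\ge\frac14(1-p_0)\E f^2$. By the choice of $q$, we conclude that
$\E f^2+\E|\nabla f|^2\le C$ when $\beta\le e^{-2qT}$. Therefore
\begin{equation}\label{tail}
\Pr[U\ge T]\le Ce^{-2qT}+o(1),\qquad
\E\big(|\nabla U|^2\,1_{\{\chi=1,\ T<U<T+1\}}\big)\le Ce^{-2qT}.
\end{equation}

\medskip\noindent{\bf Step 2: linearization.}
Where $d<1$, the line $L'$ is the graph of a map $\varphi:L\to L^\perp\cong Q$.
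In the metrics given by $u$ and $\Theta$ we have
$|\varphi|=we^{u-u'}/\sqrt{1-d^2}$. If $\zeta,\zeta'$ are local holomorphic
sections of $L,L'$, then $\varphi(\zeta)=[\zeta']/\lambda$, where
$\lambda=\langle\zeta',\zeta\rangle/|\zeta|^2$. Differentiating $\lambda$ shows
that
$$|\db\varphi|\le C\,d\,|dF|\,|\varphi|\qquad\text{where }d\le\tfrac12,
\text{ away from }\Sigma .$$
Let $\iota(a)=\min(1,(1-a)^+)$, and define a section of $\Hom(L,Q)$ by
$$v=\rho^{-1}\varphi\cdot\iota(U-T)\,\iota(4d-1)\,\iota(|u-u'|-1).$$
It is a continuous function of the pair of values $(y,y')$, and $|v|\le Ce^T$.

Let $\chi_1$ be a cutoff like $\chi$, with the distances $6$ and $8$ in place
of $4$ and $6$. Then $|\db(\chi_1v)|\le f_1+f_2$, where
\begin{align*}
f_1&=Ce^T\big(d\,|dF|+(|dF|+|dF'|)1_{\{d\ge1/4\}}
+(|\nabla u|+|\nabla u'|)1_{\{|u-u'|\ge1\}}+|\nabla\chi_1|\big),\\
f_2&=Ce^T|\nabla U|\,1_{\{\chi=1,\ T<U<T+1\}} .
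\end{align*}
The field $|\nabla u|$ is integrable, because $u$ and $\Delta u$ are. As the
labellings are $\eta$-close, $\E f_1=o(1)$. By (\ref{tail}),
$\|f_2\|_2\le Ce^{(1-q)T}$.

Let $m(\tau)$ be the mean of $\chi_1v$ over the circle of radius $\tau$ about
$z$, after parallel transport to $z$ along the radii. In this gauge the
connection form is the radial integral of the curvature $K$ of $\Hom(L,Q)$.
Averaging $\db$, written in polar coordinates, over the circle gives
$$\big|m'(\tau)+\kappa\tanh(\tau/2)\,m(\tau)\big|\le
C\,\big[f_1+f_2\big]_\tau+Ce^T\int_0^\tau\big[\,|K-\kappa|\,\big]_{\tau'}\,d\tau',$$
where $[\ \cdot\ ]_\tau$ is the mean over the circle of radius $\tau$. Define
$$\calM(\chi_1v)(z)=\int_R^{R+1}\cosh^{2\kappa}(\tau/2)\,m(\tau)\,d\tau .$$
The operator $\calM$ is parallel transport multiplied by a bounded radial
kernel $k$. The mean over circles of radius $\tau$ has norm at most
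$(1+\tau)e^{-\tau/2}$ on $L^2(\HH^2)$. Since $\kappa<\frac12$, we may fix
$R=R(\kappa)$ so that convolution with $k$ has norm at most $\frac14$ on
$L^2(\HH^2)$.

Integrating the differential inequality bounds $|v-\calM v|$ by the sum of a
field of mean at most $Ce^T\beta+o(1)$ and a field of $L^2$ norm at most
$Ce^{(1-q)T}$. Since also $|v-\calM v|\le Ce^T$, we obtain
$$\|v-\calM v\|_2\le Ce^{(1-q)T}+Ce^T\sqrt\beta+o(1).$$
Put $\theta=\sqrt p/40$. Choosing the constants in the order stated above, we
get
\begin{equation}\label{almost}
\|v-\calM v\|_2\le\theta/2,\qquad\Pr[U\ge T]\le p/8 .
\end{equation}

\medskip\noindent{\bf Step 3: counting.}
We return to finite $n$, and fix the member $(\sigma,y)$. Embed $\Hom(L,Q)$
isometrically in $\End(\C^{r+1})$ by $\varphi\mapsto
e^ue^{\Theta/2}\varphi\Pi$, where $\Pi$ is the projection onto $L$. Define
$\calM_n$ on $L^2(Z;\End(\C^{r+1}))$ by the formula for $\calM$. At the point
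$(x,z)$ we use the parallel transport of the label $y(x)$, preceded by
orthogonal projection onto the fiber. The kernel of $\calM_n$ is dominated
by that of convolution with $k$ on $S^O(\sigma)$.

Let $\calM_n'$ be the compression of $\calM_n$ to the set of points of
injectivity radius greater than $2j(R+1)$. Then
$$\tr(\calM_n'^*\calM_n')^j\le Cn\,k^{*2j}(0)\le Cn\,16^{-j}.$$
So $\calM_n'$ has at most $Cn4^{-j}$ singular values greater than $\frac12$.
Let $j\to\infty$ so slowly that the discarded set has measure tending to $0$.
Then $\calM_n'=\calM^1+\calM^2$, where $\calM^1$ has rank $o(n)$ and
$\|\calM^2\|\le\frac12$.

The estimate (\ref{almost}) holds in every limit. So, for large $n$, every
member $(\sigma',y')$ of the subfamily satisfies $\|v-\calM_n'v\|_2\le\theta$ and
$\Pr[U\ge T]\le p/4$. Thus $v$ lies within $2\theta$ of the range of
$(1-\calM^2)^{-1}\calM^1$. This is a subspace of dimension $o(n)$ which does
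not depend on $(\sigma',y')$. As $\|v\|_2\le Ce^T$, the subfamily splits into
$e^{o(n)}$ parts, in each of which any two members satisfy
$\|v'-v''\|_2\le5\theta$.

For two such members we discard four sets, each of measure at most $p/4$.
The first three are $\{U'\ge T\}$, $\{U''\ge T\}$ and $\{|v'-v''|>\frac14\}$.
The last is the set where $y$ leaves a fixed large compact set, or $y'$ or
$y''$ is not within $\eta$ of $y$. On what remains all the cutoffs equal $1$,
and for small $\eta$
$$w(y',y'')\le2|\varphi'-\varphi''|=2\rho\,|v'-v''|\le\rho/2 .$$
So each part has width $\rho/2$. \qed

\section{Cutting and Regluing}

In this section we prove:

\begin{Th}\label{rare}
There is no non-constant typical curve $F$ in $\PP^r$ such that $Q$ is
semistable and $(1+\frac1r)\deg F<\frac12$.
\end{Th}

Suppose that $F$ is one. It is not almost surely equal to a fixed map. Such a
map would be $G$-invariant and of finite energy. It would therefore extend to
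the compactified modular curve, and have $\deg F\ge2\pi/(\pi/3)=6$.

Fix a closed disk $B_0$ inside $D$. By analytic continuation, $F|_{B_0}$ is a
non-constant random element of $L^1(B_0;\PP^r)$. Choose a ball in this metric
space which has probability strictly between $0$ and $1$ and has null
boundary. The {\em color} of a label is $1$ if its curve, restricted to $B_0$,
lies in this ball, and $0$ otherwise. Let $c_0$ be the constant of Lemma
\ref{entropy} for the process of colors. Choose $\theta_0\in(0,\frac12)$ whose
binary entropy $h(\theta_0)$ is at most $c_0/24$.

We will choose a small $p$ and a large $A$ in Lemma \ref{window}, depending
only on $F$. Propositions \ref{rigid} and \ref{HE} then give $\beta$, a
$\beta$-curve over $F$, and $\eta$ and $\delta_0$.

The $\beta$-curve is typical. So, for $n$ in some infinite sequence, there are
sets $\calA_n\subset\calG_n$ of probability at least $e^{-n}$, and labellings of
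their members whose empirical laws tend uniformly to that of the
$\beta$-curve. By tightness, we may divide the space of labels into finitely
many cells of arbitrarily small diameter and one cell of arbitrarily small
probability. Keep only the members of $\calA_n$ which give the most common
assignment of cells to the points of $\Omega$. We may thus assume that any two
of the labellings are $\eta$-close, and that
\begin{equation}\label{dense}
\Prob_n[\calA_n]\ge e^{-C_0n}.
\end{equation}
Note that $C_0$ is fixed before $\delta$ is chosen.

Let $\calN_\delta$ be the set of matchings within distance $\delta$ of $\calA_n$.
We will find $c>0$ such that, for every sufficiently small $\delta$ and all
large $n$,
\begin{equation}\label{growth}
|\calN_{2\delta}|\ge e^{cn}\,|\calN_\delta| .
\end{equation}
Applied to more than $C_0/c$ consecutive dyadic values of $\delta$, this
contradicts (\ref{dense}).

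For each $\omega\in\calN_\delta$, choose $\sigma\in\calA_n$ within distance
$\delta$, with its labelling $y$. Let $J$ be a set of $m=\lfloor3\delta
n\rfloor$ edges of $\omega$, and let $\partial J$ be the set of their $2m$ halves.
For $J$ uniform, each bounded local average has variance $O(1/n)$. So for each
$\omega$ we may call at least half of the pairs $(\omega,J)$ {\em good}, in such
a way that the following holds. In every limit of good pairs, conditionally on
$(\sigma,\omega,y)$, the edges of $\omega$ belong to $J$ independently with
probability $\delta$.

Put
$$\ell=\tfrac12\log(1/\delta),\qquad\alpha=A/t,\qquad
\calS=\{z:\ |\log|z||\le\ell,\ \ 2\alpha\le\arg z\le\pi-2\alpha\}.$$
For small $\delta$ we have $\delta\ll\alpha\ll e^{-\ell}$. The sector $\calS$ is
invariant under $a$, and has area comparable to $\ell/\alpha$. In the rest of
this section, constants depend only on $F$ and $B_0$, and $o(1)$ tends to $0$
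with $\delta$.

Let $\calT$ consist of the Farey triangles $(j,j+1,\infty)$ for $0\le j\le
e^\ell/2$, together with, for $j\ge1$, those below the edge $(j,j+1)$ whose
denominators are at most $(c_1/\alpha j)^{1/2}$. This is a subtree. The number
of triangles below $(j,j+1)$ is comparable to $c_1/\alpha j$, and their centers
have heights at least a constant times $\alpha j/c_1$. Write $W=W(\calT)$. For a
small constant $c_1$ it follows that
\begin{equation}\label{size}
|\calT|\asymp\ell/\alpha,\qquad\text{and }\gamma B_0\subset\calS
\text{ for all but a proportion $o(1)$ of }\gamma\in W .
\end{equation}
For $x\in\Omega$, let $P(x)\in\{0,1\}^W$ be the list of the colors of the
labels $y(x\gamma)$, $\gamma\in W$, where $G$ acts through $\sigma$.

\begin{Lm}\label{window}
If $p$ is small and $A$ is large, then the following holds for small $\delta$
and large $n$. Let $(\omega,J)$ and $(\omega',J')$ be good pairs with
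$\omega-J=\omega'-J'$, whose labellings satisfy $\Pr[d>e^{-t}]\le2p$. Then the
arrays
$$(P(\omega x))_{x\in\partial J}\qquad\text{and}\qquad
(P(\omega'x))_{x\in\partial J}$$
differ in at most a proportion $\theta_0$ of their entries.
\end{Lm}

\Pf Pass to a limit, and condition on $x\in\partial J=\partial J'$. Let $F_x$ and
$F_x'$ be the curves in the two labels of $x$. Both are holomorphic on all of
$\HH^2$. The edge which is cut at $x$ is the imaginary axis, and $x$ lies on its
right.

We will use the fact that a $G$-orbit has at most $C(1+1/h)$ points of height at
least $h$ in a vertical strip of width one \cite[Lemma 2.10]{Iw}. Summing over
strips and using the symmetry $a$, we get, for all $z$,
\begin{equation}\label{orbit}
\#\{\gamma:\ |\log|\gamma z||\le\ell+1,\ \ \sin\arg\gamma z\ge\tau\}
\le C(e^\ell+\ell/\tau).
\end{equation}

We first compare $F_x$ and $F_x'$ on the region
$$B=\{z:\ |\log|z||\le\ell+1,\ \ \delta\le\arg z\le2\delta\},$$
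whose area is comparable to $\ell/\delta$. Let $z$ be uniform in $B$. If
$|z|\ge1$, the path in the Farey tree from $(0,1,\infty)$ to $z$ crosses at most
$e^{\ell+1}$ vertical edges. It then crosses the semicircles above $z$, whose mean
number is at most $C\sum_{jj'\le1/\delta}1/jj'\le C\ell^2$. The case $|z|\le1$ is
symmetric. Each step of the corresponding path from $x$ uses an edge of $J$, or
one where $\sigma\ne\omega$, with probability at most $C\delta$. The same holds
for the primed data. As $\delta(e^\ell+\ell^2)\to0$, with probability $1-o(1)$
the pair $(x,z)$ represents the same point of $Z$ for $\sigma$ and for $\sigma'$.

For $(x',z')\in Z$, let $N(x',z')$ be the number of $\gamma$ with $\gamma z'\in B$
and $x'\gamma^{-1}\in\partial J$. Before conditioning, its mean is comparable to
$\ell$, and its second moment is at most $C\ell^2$, by (\ref{orbit}) and the
independence of $J$. The law of the point represented by $(x,z)$ has density
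$N/\E N$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{far}
d(F_x(z),F'_x(z))\le e^{-t}\quad\text{with probability at least }1-C\sqrt p-o(1).
\end{equation}

Next we carry this estimate across the cut. Write $\xi=\log|z|$ and
$\vartheta=\pi-\arg z$, so that the area element is $d\xi\,d\vartheta/\sin^2\vartheta$.
For $\vartheta\ge\alpha$ put
$$f_x=\Big(\log d(F_x,F_x')+\frac t\pi(\vartheta-\alpha)\Big)^+ .$$
Then $0\le f_x\le t$. Also $f_x$ vanishes where $\vartheta=\alpha$ and where $d\le
e^{-t}$. Since $\vartheta$ is harmonic, $\Delta f_x\ge-e_x-e_x'$. Let $\psi(\xi)$ be a
cutoff with bounded derivatives, equal to $1$ on $[-\ell,\ell]$ and supported in
$[-\ell-1,\ell+1]$. Let $M(\vartheta)$ be the conditional expectation of $\int\psi
f_x\,d\xi$. Then $M(\alpha)=0$, and
$$M''(\vartheta)\ge-Ct-\int\frac{\psi\,\bar e}{\sin^2\vartheta}\,d\xi ,$$
where $\bar e$ is the conditional expectation of $e_x+e'_x$. By independence, $\bar
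e$ is a $G$-invariant function on $\HH^2$ with $\int_D\bar e\le C$.

By (\ref{far}), there is $\vartheta_1\in[\pi-2\delta,\pi-\delta]$ with
$M(\vartheta_1)\le t\ell(C\sqrt p+o(1))$. The Green function of the interval
$[\alpha,\vartheta_1]$ at $(\vartheta,\vartheta')$ is at most
$(\vartheta-\alpha)(\pi-\vartheta')$. Apply (\ref{orbit}) to the range
$\vartheta'\le\pi/2$ and to the dyadic ranges of $\pi-\vartheta'$. This gives
$$\int_\alpha^{\vartheta_1}\!\!\int(\pi-\vartheta')
\frac{\psi\,\bar e}{\sin^2\vartheta'}\,d\xi\,d\vartheta'
\le C(e^\ell+\ell/\alpha+\ell^2)\le Ct\ell/A .$$
Therefore
$$M(\vartheta)\le(\vartheta-\alpha)\,t\ell\,\big(C\sqrt p+C/A+o(1)\big).$$
At a point where $\vartheta\ge2\alpha$ and $d>e^{-A/2\pi}$, we have $f_x\ge
t(\vartheta-\alpha)/2\pi$. Markov's inequality on each ray shows that the mean of
$d(F_x,F'_x)$ over $x$ and $\calS$ is at most
$$\eps_1=C\sqrt p+C/A+o(1).$$

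With probability $1-o(1)$ we have $\sigma x=\omega x$ and $\sigma'x=\omega'x$, and
then
$$F_{\omega x}=F_x\circ a,\qquad F'_{\omega'x}=F_x'\circ a .$$
The sector $\calS$ is invariant under $a$, and $\omega'x$ has the same law as $x$. We
use the last estimate once at $x$ and once at $\omega'x$. It follows that
$d(F_{\omega x},F_{\omega'x})$ has mean at most $2\eps_1+o(1)$ on $\calS$.

The disks $\gamma B_0$ are disjoint. So by (\ref{size}), the $L^1(B_0)$ distance
between $F_{\omega x}\circ\gamma$ and $F_{\omega'x}\circ\gamma$ has mean at most
$C\eps_1+o(1)$ over $x$ and $\gamma\in W$. The first of these maps has the law of
$F$, and the ball which defines the colors has null boundary. So the two colors
differ with probability at most $\theta_0/2$, if $p$, $1/A$ and $\delta$ are small.
\qed

We can now prove (\ref{growth}). Fix a partial matching with $2m$ unmatched
half-edges. It has $(2m-1)!!$ completions $(\omega,J)$, and we count the good ones.
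The corresponding matchings $\sigma$ are at mutual distance at most $3\delta$. So
Proposition \ref{rigid} divides the good completions into $e^{o(n)}$ classes, to each
of which Lemma \ref{window} applies.

Fix a member $(\omega,J)$ of one class, with its function $P$. As $\omega'$ runs over
the class, the array $(P(\omega'x))_{x\in\partial J}$ takes at most
$$e^{2m|W|h(\theta_0)}\le e^{c_0m|\calT|/2}$$
values. Fix one of them. Each $x\in\partial J$ then has a type
$(P(x),P(\omega'x))$, and must be matched to a half-edge of the reversed type. If
$m_i$ half-edges have type $i$, the number of such matchings is at most
$$\prod_i(m_i!)^{1/2}\le(2m-1)!!\;e^{-m\Ent+o(n)},$$
where $\Ent$ is the entropy of the distribution of types. This is at least the
entropy of the distribution of $P$ on $\partial J$. Since $(\omega,J)$ is good, Lemma
\ref{entropy} shows that the limit of the latter is at least $c_0|\calT|-1$.

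Thus the proportion of good completions is at most
$$\exp\big(-m(\tfrac12c_0|\calT|-1)+o(n)\big).$$
By (\ref{size}),
$$m|\calT|\asymp n\,\frac{\delta\ell t}{A}=n\,\frac{\beta}{2A},$$
{\em which does not depend on $\delta$}. So the proportion is at most
$\frac12e^{-cn}$, for some $c>0$ independent of $\delta$.

If a partial matching has a good completion, then all of its completions lie in
$\calN_{2\delta}$. Counting good pairs, we get
$$\frac12\,|\calN_\delta|\binom{3n}{m}\le\frac12e^{-cn}\,|\calN_{2\delta}|\binom{3n}{m}.$$
This is (\ref{growth}), and Theorem \ref{rare} is proved. \qed

\section{Linear Series}

In this section we complete the proofs of Theorems \ref{curves} and \ref{main}.
Semistability comes from an argument which is familiar from the study of the
bundles $Q$ on general curves; compare \cite{Bu}.

\begin{Lm}\label{span}
Let $V(z)\subset\C^{r+1}$, $z\in\HH^2$, be a holomorphic family of subspaces of
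codimension $j\ge1$, not all contained in one hyperplane. Then their Pl\"ucker vectors
span a space of dimension at least $j+1$.
\end{Lm}

\Pf The Zariski closure of the family in the Grassmannian is irreducible, and has the
same Pl\"ucker span. Choose an irreducible curve in it through finitely many subspaces
which together span $\C^{r+1}$. Let $E$ be the quotient bundle, of rank $j$, on the
normalization of this curve. A section of $E^*$ is a linear form which vanishes on all
the subspaces, so it is zero. On a curve, $E$ is generated by $j+1$ general vectors of
$\C^{r+1}$. This gives an exact sequence
$$0\to E^*\to\calO^{j+1}\to\det E\to0 .$$
As $E^*$ has no sections, the $j+1$ resulting sections of $\det E$ are independent. They
are linear forms in the Pl\"ucker coordinates. \qed

\noindent{\bf Proof of Theorem \ref{curves}}:\quad Assume the theorem in all dimensions
less than $r$. Let $F$ be a typical curve in $\PP^r$, not contained in a hyperplane, of
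degree $s<r/(2r+2)$. By Theorem \ref{rare}, it is enough to show that $Q$ is semistable.
For $r=1$ there is nothing to show.

Let $(F,Q')$ be typical, where $Q'$ has rank $r-j$ with $1\le j<r$, and has finite
degree. Let $V$ be the preimage of $Q'$ in $\C^{r+1}$. Its Pl\"ucker map is a typical
curve, of degree $s-\deg Q'$. The span of this curve is constant by Lemma
\ref{basic}(b). It has dimension at least $j+1$ by Lemma \ref{span}, because $V$ contains
$L$. Composing with a linear surjection $\Lambda$ from the span to $\C^{j+1}$, we obtain
a typical curve in $\PP^j$ which is not contained in a hyperplane.

This operation does not increase the degree. Indeed, let $\zeta$ be a non-vanishing
holomorphic Pl\"ucker vector. Lemma \ref{basic}(a), applied to the bounded field
$\frac12\log(|\Lambda\zeta|^2/|\zeta|^2+\eps)$, shows that the non-negative field
$\frac12\Delta\log(|\Lambda\zeta|^2+\eps|\zeta|^2)$ has mean at most $s-\deg Q'$. Now let
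$\eps\to0$ and use Fatou's lemma.

By induction,
$$s-\deg Q'\ge\frac{j}{2(j+1)}>\frac{j}{2(r+1)}>\frac jr\,s .$$
So $\deg Q'<\frac{r-j}{r}s$, as required. \qed

\noindent{\bf Proof of Theorem \ref{main}}:\quad It remains to prove the lower bound in
(a). First fix $r$ and $s<r/(2r+2)$, and suppose that $\Prob_n[d_r(S^C)\le sn]$ does not
tend to $0$. For each $\sigma\in\calG_n$ with this property, removing base points gives a
holomorphic map $S^C\to\PP^r$ of degree at most $sn$, whose image is not contained in a
hyperplane.

Let $\Pi$ be the projection onto the corresponding line. After a projective
transformation we may assume, as in \cite{BLY}, that the mean of $\Pi$ over $S^O$ is
$\frac1{r+1}I$. To arrange this, one minimizes the mean of $\log\tr(X\Pi X^*)$ over $X\in
SL(r+1,\C)$. This function is proper because hyperplanes have measure zero.

Label $x\in\Omega$ by the lift of $\Pi$ to $\{x\}\times\HH^2$. The mean energy is at most
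$s$, so these labellings are tight in $L^2_{loc}$. Their empirical laws therefore have a
compact set of limit points. One of these is typical, since otherwise finitely many
neighborhoods, each met with probability tending to $0$, would cover them all.

By Lemma \ref{reg} and lower semicontinuity of the energy, this limit is a typical curve
of degree at most $s$. Its span is constant, and $\E\Pi=\frac1{r+1}I$, so it is not
contained in a hyperplane. This contradicts Theorem \ref{curves}. As
$g=(\frac12+o(1))n$, we have shown that for each fixed $r$,
$$\Prob_n\Big[d_r(S^C)\ge\Big(\frac r{r+1}-\frac\eps3\Big)g\Big]\to1 .$$

Finally, take $r_0\ge3/\eps$, and apply this for $r\le r_0$. Requiring sections to vanish
at a point shows that $d_{r+1}\ge d_r+1$. Hence, for $r>r_0$ and $g$ large,
$$d_r-r\ge d_{r_0}-r_0\ge(1-\eps)g .$$
This gives (a) for all $r$ at once. \qed

\end{document}
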